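# The Lukyanov–Zamolodchikov formula for the sinh-Gordon model

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every coupling $\gamma$ below an absolute constant, we prove that the infinite-volume one-point function of the probabilistic sinh-Gordon model is given by the Lukyanov–Zamolodchikov formula on the whole range $|\alpha|<Q$. We deduce the exact vacuum energy density. The proof constructs the quantum Lax line inside the path integral as a positive one-dimensional gas.

## 1. Introduction

The sinh-Gordon measure has formal density $\exp\big(-\int(\frac1{4\pi}|\nabla\phi|^2+2\mu\cosh\gamma\phi)\big)$. All exponentials are normalised by circle averages: $V_\alpha=\lim\epsilon^{\alpha^2/2}e^{\alpha\phi_\epsilon}$. Put
$$b=\tfrac\gamma2,\quad g=2b^2,\quad \omega=1+b^2,\quad Q=b+\tfrac1b,\quad \Lambda=\sqrt{\mu\sin\pi b^2},$$
$$\kappa=\Lambda^2\Gamma(\omega)^2=-\frac{\pi\mu\,\Gamma(1+b^2)}{\Gamma(-b^2)}.$$
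Lukyanov and Zamolodchikov [LZ] predicted that $\langle V_\alpha(0)\rangle$ in the plane equals
$$\mathcal G_{LZ}(\alpha)=\kappa^{-\alpha^2/4\omega}\exp\int_0^\infty\Big[\frac{\alpha^2}2e^{-2t}-\frac{\sinh^2(\alpha bt)}{2\sinh(b^2t)\sinh t\,\cosh\omega t}\Big]\frac{dt}t .$$

Let $\mathcal G_R(\alpha)$ be $\langle V_\alpha(0)\rangle$ in the disc of radius $R$ with zero boundary values. Let $\langle\cdot\rangle_{\mathcal C_R}$ be the model on the cylinder of radius $R$ constructed in [GGV]. Let $\lambda_0(\mu)$ be its ground state energy at $R=1$.

**Theorem.** *There is an absolute constant $\gamma_0>0$ such that the following hold for all $0<\gamma<\gamma_0$ and $\mu>0$.*

*(a) For every $\alpha\in(-Q,Q)$,*
$$\lim_{R\to\infty}\mathcal G_R(\alpha)=\lim_{R\to\infty}\langle V_\alpha(0)\rangle_{\mathcal C_R}=\mathcal G_{LZ}(\alpha).$$

*(b) We have*
$$\lim_{R\to\infty}\frac{\lambda_0(\mu R^{\gamma Q})}{2\pi R^2}=\frac{m^2}{8\sin(\pi b^2/\omega)},\qquad\text{where}\quad m=\frac{4\sqrt\pi\,\kappa^{1/2\omega}}{\Gamma(\frac1{2\omega})\,\Gamma(1+\frac{b^2}{2\omega})}.$$

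These are the two infinite-volume conjectures listed in [GGV]. The constant in (b) is the prediction of [DdV, Z].

**Previous results.**

- Barashkov, Oikarinen and Wong [BOW] bounded the free energy from above and below.
- Abdelghani, Bauerschmidt, Bodineau and Dagallier [ABBD] constructed the model on $\mathbb R^2$ and proved a mass gap for $b^2<1/2$. The hierarchical model is treated in [ABHZ].
- For the sine-Gordon model at its free fermion point, the Lukyanov–Zamolodchikov formula was proved in [BMW].
- The rigorous work on form factors [Ko] and on Lukyanov's integrals [Wa] has not been linked to the path integral.

To my knowledge, neither (a) nor (b) was known for any $\gamma>0$.

**What is not proved.** The formulas are expected for all $\gamma<2$. I prove them only for $\gamma<\gamma_0$, and I do not compute $\gamma_0$. I do not prove that $m$ is the mass gap.

**Method.** Sections 3–7 prove a shift equation for $\alpha\mapsto\alpha+\gamma/2$. We attach to the vertex operator a segment of the quantum Lax connection, known in physics from [BLZ, Ru]. A zero-free theorem makes its expectation a positive gas. Flatness of the connection then links two boost limits of this gas. Each limit is a one-point function times an Anderson–Yuval gas, whose asymptotics we compute.

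Section 8 proves the reflection relation conjectured in [FLZZ]. The two equations determine the answer, as in Teschner's argument for the DOZZ formula.

**Conventions.** $C$ denotes absolute constants. $K$ denotes constants that may depend on $\gamma,\mu$ and on the exponents $\alpha,u$ below, but never on $R$, $L$, $\theta$ or a configuration. We take $g$ so small that finitely many inequalities of the form $Cg\le1$ hold.

## 2. Real estimates

Let $D=\{|z|<R\}$. The free field $\psi=\gamma\phi$ in $D$ has covariance
$$G(z,w)=2g\log\frac{|R^2-z\bar w|}{R|z-w|}.$$
Write $G_z=G(z,\cdot)$, and $G\rho$ for the potential of $\rho$. For $\sigma=\pm$, the chaos $M_\sigma=\lim\epsilon^ge^{\sigma\psi_\epsilon}d^2z$ has mean density $\varrho(z)^g$, where $\varrho=(R^2-|z|^2)/R$.

For a shift $\Phi$ with $|\operatorname{Im}\Phi|<\pi/2$ and $e^{|\Phi|}\in L^4$, define
$$Z(\Phi)=\mathbb E\exp\Big(-\mu\sum_\sigma\int\eta\,e^{\sigma\Phi}dM_\sigma\Big),\qquad F(\Phi)=\log\frac{Z(\Phi)}{Z(0)} .$$
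Here $\eta=1$ unless we mention *holes*. In that case $\eta$ vanishes on finitely many discs in the strip $|\operatorname{Im}z|\le1$. We write $\langle\cdot\rangle_\Phi$ for the normalised weighted expectation and $\mathrm{Cov}_\Phi$ for the covariance kernel of $\psi$. Real shifts are denoted by $U$.

We use the following known facts.

**(A)** The model is the limit of its lattice approximations, in which a real shift is an external field ([Si], [ABBD, App. C]). Hence the Markov property, Prékopa's theorem, and the FKG, Griffiths and Brascamp–Lieb inequalities apply. Chaos masses have negative moments, and $|z|^{-\gamma\alpha}$ is a.s. locally $M_\sigma$-integrable for $\alpha<Q$.

**(B)** [ABBD, §3 and Cor. 2.2–2.3] Suppose $b^2<1/2$ and there are no holes. Then $\mathrm{Cov}_U\le\mathrm{Cov}_0$ pointwise. The smeared kernel $\mathrm{Cov}_0$ decays exponentially, uniformly in the domain.

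Girsanov's theorem gives
$$dF[\Psi]=-\mu\int\eta\Psi(P_+-P_-),\qquad P_\sigma(z)=\varrho^ge^{\sigma\Phi(z)}\frac{Z(\Phi+\sigma G_z)}{Z(\Phi)},\tag1$$
and $\langle\psi(x)\rangle_\Phi=dF[G_x]$. Therefore
$$d\log P_\sigma(z)[G_x]=\sigma\int_0^1\mathrm{Cov}_{U+\sigma\tau G_z}(x,z)\,d\tau .\tag2$$
By FKG, the measure $\nu_x=\mu\eta\,d(P_+-P_-)[G_x]\,d^2z$ is a sum of two positive measures. It satisfies
$$d\langle\psi(x)\rangle[\Psi]=-\int\Psi\,d\nu_x,\qquad \mathrm{Cov}_U(x,\cdot)=G_x-G\nu_x,\qquad \nu_x(D)\le1 .\tag3$$
The last bound holds because $G\nu_x\le G_x$.

**Lemma 1.** *For all $R$, $U$ and holes,*
$$0\le\mathrm{Cov}_U(x,y)\le k(x-y),\qquad k(x):=2g\log^+\tfrac1{|x|}+Ke^{-|x|/K}.$$
*The constant $K$ is locally bounded in $\gamma$.*

*Proof.* By (3), covariances are subharmonic in each variable off the diagonal. Consider the disc of radius $r$ without holes. For $|w|=r/2$, $\mathrm{Cov}_0(0,w)$ is at most a smeared two-point function. That function is continuous in $\gamma$, and tends to zero as $r\to\infty$ by (B). The maximum principle gives
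$$\mathrm{Cov}_0(0,w)\le\epsilon(r)G(0,w)\quad\text{for } r/2\le|w|<r,$$
with $\epsilon(r)\to0$. Choose $r_0$, locally uniformly in $\gamma$, with $\epsilon(r_0)\le\frac12$.

Let $B=B(x,r)$ avoid $y$ and the holes, and condition on the field outside $B$. By (B) and Griffiths, the conditional covariance is at most that of the unshifted model in $B$. The derivative of the conditional mean of $\psi(x)$ in the boundary values is the normal derivative of this covariance, divided by $4\pi g$. It therefore lies between $0$ and $\epsilon(r)$ times the uniform probability on $\partial B$. For $v=\mathrm{Cov}_U(\cdot,y)$, extended by zero, FKG now gives
$$v(x)\le\epsilon(r)\operatorname{avg}_{\partial B}v .$$

Put $\bar v(r)=\sup_{|x-y|\ge r}v(x)$ and $r_1=10(r_0+1)$. At least half of any circle of radius $r_1/2$ is at distance more than $r_0$ from the strip. Hence $\bar v(r+r_1)\le\frac34\bar v(r)$. Since $v+2g\log|\cdot-y|$ is subharmonic, we also have $v(x)\le2g\log(r/|x-y|)+\bar v(r)$ for $|x-y|\le r$. These two bounds give $\bar v(1)\le K$, and then the lemma. ∎

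Lemma 1 and (2)–(3) have the following consequences, which we use freely.

- At $U=0$ we have $P_\sigma\le K$.
- The density of $\nu_x$ is at most $\mu(P_++P_-)k(x-\cdot)$.
- Adding $G\xi$ to $U$ changes $\log P_\sigma$ and $\langle\psi\rangle+U$ by at most $k*|\xi|$. It changes $\mu\eta(P_++P_-)$ by at most $\|\xi\|$ in $L^1$, where $\|\xi\|$ is the total variation.

**Proposition 2.** *For $|\alpha|<Q$, the two limits in part (a) of the Theorem exist and have a common positive value $\mathcal G(\alpha)$. For small $\alpha$ it is continuous in $\gamma$.*

*Proof.* Take $\alpha\ge0$ and $r$ large. Let $\langle\cdot\rangle$ be the model on a disc or cylinder of radius at least $r$. The cylinder measure is also a Markov limit of even ferromagnetic lattice measures. Its covariance is bounded away from the diagonal by stationarity. So the proof of Lemma 1 applies to it.

Let $H$ be the harmonic extension of $\psi$ into $B=B(0,r)$, and let $e^{X(H)}$ be the conditional expectation of $V_\alpha(0)$. Then $X(0)=\log\mathcal G_r(\alpha)$. All estimates below are uniform in the regularisation of $V_\alpha$. By (3),
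$$dX[\dot H]=\int_0^{\alpha/\gamma}\Big(\dot H(0)-\int\dot H\,d\nu_0\Big)dt,$$
where $\nu_0$ belongs to the model in $B$ with shift $H+tG_0$.

As in Lemma 1, both $X$ and $\epsilon H(0)-X$ are increasing, with $\epsilon=Ke^{-r/K}$. FKG and Jensen give
$$0\le\log\langle e^X\rangle-\langle X\rangle\le\log\langle e^{\epsilon H(0)}\rangle\le Ke^{-r/K}.$$

Put $A=\int_Be^{4|H|}$, so that $\langle A\rangle\le Kr^2$. Let $\chi_r$ be a smooth cutoff equal to $1$ on $B(0,r/4)$ and supported in $B(0,r/2)$. Then $\chi_r\dot H=GJ$ with $J$ supported in the annulus between these discs. Hence
$$\Big|\dot H(0)-\int\chi_r\dot H\,d\nu_0\Big|=\Big|\int\mathrm{Cov}(0,\cdot)J\Big|\le Ke^{-r/K}\sup_{B(0,3r/4)}|\dot H| .$$
Taking $\dot H=1$ shows that $(1-\chi_r)\nu_0$ has mass at most $Ke^{-r/K}$.

Along the segment from $0$ to $H$, the density of $(1-\chi_r)\nu_0$ is at most $\exp(Kr^3A+|H|)$. Indeed, in (1) the numerator $Z$ is at most $1$, and the exponent defining the denominator has median at most $Kr^3A$. Splitting $\int|H|(1-\chi_r)d\nu_0$ at $|H|=Kr^3A+r$ gives $|X(H)-X(0)|\le Ke^{-r/K}A$.

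Thus $|\log\langle V_\alpha(0)\rangle-\log\mathcal G_r(\alpha)|\le Ke^{-r/K}$. For small $\alpha$ this is locally uniform in $\gamma$, and $\mathcal G_r$ is continuous in $\gamma$ by $L^2$ continuity of the chaos. ∎

## 3. Complex shifts

The next proof combines Ginibre's duplicate variables with hyperbolic complete monotonicity [Bo, Sj].

**Lemma 3.** *Let $h$ be real with $\|h\|_\infty<\pi/4$. Then $Z(U+ih)\ne0$ and $|\operatorname{Im}\langle\psi(x)\rangle_{U+ih}|\le\|h\|_\infty$. If $\zeta\in\mathbb C$ and $|\zeta|\,\|h\|_\infty\le\pi/8$, then*
$$|\langle\psi(x)\rangle_{U+\zeta h}-\langle\psi(x)\rangle_U|\le1,\qquad |P_\sigma(z;U+\zeta h)|\le5P_\sigma(z;U).\tag4$$

*Proof.* Work on the lattice. Write $|Z|^2$ as an integral over two copies $u\pm v$. The potentials add up to a multiple of $\cosh(u+U)\cosh(v+ih)$.

The function $(\operatorname{arcosh}w)^2$ has the completely monotone derivative $2\int_0^\infty(w+\cosh x)^{-1}dx$. So each Gaussian edge weight for $v$ is a positive mixture of weights $e^{-t\cosh(v_j-v_l)}$. Given $u$, the $v$-integral is therefore a positive mixture of integrals
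$$I=\int e^{-\sum t_{jl}\cosh(v_j-v_l)}dv,\qquad t_{jl}\ge0,$$
on a graph whose boundary vertices carry the values $0$ or $-ih_j$. Let $I_x$ be the same integral with $v_x$ inserted. It suffices to show that $I>0$ and $|\operatorname{Im}I_x|\le\|h\|_\infty I$.

Integrate out an interior vertex $o\ne x$. With $A=\sum_jt_{oj}e^{-v_j}$ and $B=\sum_jt_{oj}e^{v_j}$, the result is the Bessel function
$$2K_0(\sqrt{AB})=\int_0^\infty e^{-\tau AB-1/4\tau}\frac{d\tau}\tau,\qquad AB=\sum_{j,l}t_{oj}t_{ol}\cosh(v_j-v_l).$$
This is a positive mixture of the same form on a smaller graph. Fubini applies because all imaginary differences are smaller than $\pi/2$.

When only $x$ remains, $B=\bar A$, and the edges between boundary vertices give positive factors. Shifting the contour gives $I>0$ and $I_x=-i\arg(A)\,I$, as required.

Both claims pass to the continuum, by Hurwitz's theorem for $\zeta\mapsto Z(U+\zeta h)$. The function $\zeta\mapsto\langle\psi(x)\rangle_{U+\zeta h}$ has imaginary part bounded by $\pi/4$ on $|\zeta|\|h\|_\infty<\pi/4$. Schwarz's lemma gives the first bound in (4). The second follows from the first and (1). ∎

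A *source* is a distribution
$$S=\tfrac12\partial_x(s_1\delta_{\mathbb R})-\tfrac\zeta2\partial_y(s_2\delta_{\mathbb R})+\xi,\qquad|\zeta|\le4,$$
supported in $[-R/2,R/2]$. Here $s_1,s_2$ are real step functions bounded by $1$, and $\xi$ is a finite real sum of point masses. Its potential is $GS=U+\zeta h$. The function $h$ is harmonic off $\mathbb R$, vanishes on $\partial D$, and has $h(t\pm i0)=\pm\pi gs_2(t)$. So (4) applies.

Put $\operatorname{lg}z=1+\log^+(1/|\operatorname{Im}z|)$. We call $S$ *tame* if $\|\xi\|\le4$. We say that $S$ has *size* at most $A\ge1$ if it lies in an interval of length $A$, $\|\xi\|\le A$, and $k*|\xi|\le A+20g\operatorname{lg}$.

Fix a smooth radial probability density $\chi$ supported in $|z|\le\frac12$. Define
$$J_S=S*\chi,\qquad \Phi^0_S=GS-GJ_S,\qquad \Xi(S)=F(GS)+\tfrac12(J_S,GJ_S).$$
Both $J_S$ and $\Phi_S^0$ vanish beyond distance $\frac12$ from the support of $S$. They satisfy $|J_S|\le C(1+\|\xi\|)$ and $|\Phi^0_S|\le Cg(1+\|\xi\|)\operatorname{lg}$. With $\mathsf m=\langle\psi\rangle_{GS}+GJ_S$, formula (1) gives
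$$d\Xi[S']=-\mu\int\Phi^0_{S'}(P_+-P_-)+\int\mathsf m\,J_{S'} .\tag5$$

**Lemma 4.**

*(a) Let $S$ be tame with $\zeta=0$, and allow holes. Then $|\mathsf m|\le K$ and $P_\sigma\le Ke^{\sigma\Phi_S^0}$. Also $\langle\psi\rangle$ is $K$-Lipschitz on $|z|\le3R/4$.*

*(b) For tame $S,\tilde S$, the difference $|\Xi(S)-\Xi(\tilde S)|$ is at most $K$ times the number of intervals $[j,j+1]$ meeting $\operatorname{supp}(S-\tilde S)$.*

*(c) If $S$ has size at most $A$, then $|\Xi(S)|\le KA^3$.*

*(d) Let $\zeta=i$. Suppose that $S$, $S+S'$, $S+S''$ and $S+S'+S''$ have size at most $A$ in a common interval, and that the supports of $S'$ and $S''$ are at distance $r$. Then*
$$|\Xi(S+S'+S'')-\Xi(S+S')-\Xi(S+S'')+\Xi(S)|\le KA^6e^{-r/K}.$$

*Proof.* (a) Interpolate along $U_t=GJ_S+t\Phi_S^0$. Put
$$\beta(t)=\sup_{z,\sigma}(\log P_\sigma-\sigma t\Phi^0_S)^+,$$
which is finite by (1). At $t=0$, both $\beta$ and $|\mathsf m|$ are at most $K$.

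By (3), the $t$-derivatives of $\mathsf m(z)$ and of $\log P_\sigma(z)-\sigma t\Phi^0_S(z)$ are averages of $\pm\int\Phi_S^0d\nu_z$ over shifts $U_t+\tau G_z$ with $|\tau|\le1$. These measures have mass at most $1$ and density at most $2\mu e^{\beta+Cg\operatorname{lg}}(ke^k)(z-\cdot)$. Splitting at $\operatorname{lg}=T$ gives
$$\int\operatorname{lg}\,d\nu_z\le T+Ke^{\beta-T/3}.$$
So the derivatives are at most $K(1+\beta)$, and Gronwall's lemma gives the first two bounds.

Now $\Delta\mathsf m$ is uniformly locally in $L^4$, so $\nabla\mathsf m$ is bounded. The gradient of $GJ_S$ is bounded because second derivatives of $G$ decay quadratically.

(b) Integrate (5), using (a) and (4).

(c) Apply (a) with $\xi=0$, then add $G\xi$, then use (4). On the unit neighbourhood of the interval this gives
$$|\mathsf m|\le KA\operatorname{lg},\qquad |P_\sigma|\le Ke^{A+Cg\operatorname{lg}},\qquad \int|P_\sigma|\le KA .$$
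Splitting at $\operatorname{lg}=2A$ yields $\int\operatorname{lg}\cdot|P_\sigma|\le KA^2$. Now integrate (5) from $0$ to $S$.

(d) By (c) we may assume $r\ge3$. First let $\zeta$ be real. The mixed derivative of $\Xi$ is the covariance of $O'$ and $O''$, where
$$O'=\psi(J_{S'})-\mu\sum_\sigma\sigma\int\Phi^0_{S'}e^{\sigma\Phi}dM_\sigma,$$
$O''$ is defined likewise, and $\Phi$ is the current shift.

By (2), the two-point density of the chaos is $P_\sigma(z)P_{\sigma'}(w)e^{O(k(z-w))}$. The covariance is therefore at most $Ke^{-r/K}$ times a product of two factors $\|J\|_1+\int|\Phi^0|(P_++P_-)$. Each factor is at most $KA^3$. This proves the bound for $\zeta\in[-4,4]$.

By (c), the mixed difference is bounded by $KA^3$ on $|\zeta|\le4$, where it is analytic. The two-constants theorem in the upper half-disc gives the bound at $\zeta=i$. ∎

## 4. The Lax line

An *end* is a pair $(p,q)\in[-1,1]^2$ with $p-q=\pm\frac12$. Fix ends $a,f$, a length $L$, and $R\ge4(L+2)$.

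A *configuration* $c$ consists of points $0=x_0<x_1<\dots<x_{n+1}=L$ with charges $(p_i,q_i)$. The first charge is $a$ and the last is $f$. The others are *flips*, either *chiral* $(\pm1,0)$ or *antichiral* $(0,\pm1)$. Put $e_i=\frac12(p_i+q_i)$ and $m_i=p_i-q_i$. We require the *spin*
$$s(t)=\sum_{x_i<t}m_i$$
to equal $\pm\frac12$ on $(0,L)$ and to vanish for $t>L$. We write $c+\sigma_t$ for $c$ with one extra bulk charge $(\sigma,\sigma)$ at $t$.

The source $S_c$ has $s_1=s_2=s$, $\xi=\sum q_i\delta_{x_i}$ and $\zeta=i$. Its potential is
$$\Phi_c(z)=g\sum_i\Big[p_i\log\frac{R^2-\bar zx_i}{R(z-x_i)}+q_i\log\frac{R^2-zx_i}{R(\bar z-x_i)}\Big].$$
Define
$$\Omega(c)=R^{g(\sum e_i)^2}\prod_{i,j}\Big(1-\frac{x_ix_j}{R^2}\Big)^{gp_iq_j}\prod_{i<j}(x_j-x_i)^{-g(p_ip_j+q_iq_j)}\,\frac{Z(\Phi_c)}{Z(0)} .$$
Write $\Phi_c=U+ih$. For $0\le\tau\le1$, the number $Z(U+i\tau h)$ is real by reflection symmetry and nonzero by Lemma 3. Hence $\Omega(c)>0$.

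If $c$ has $n_+$ chiral and $n_-$ antichiral flips, set
$$\operatorname{wt}(c)=\Lambda^ne^{\omega\theta(n_+-n_-)}\Omega(c),\qquad W_{af}(L,\theta)=\sum_c\operatorname{wt}(c).$$
Sums over configurations include Lebesgue integration over the positions of the flips. The map $p\leftrightarrow q$, $\theta\to-\theta$ is a symmetry. So we assume $\theta\ge0$, and put $\ell=e^{-\theta}$ and $Y=L/\ell$.

Let $\mathsf L=-2g\log|\cdot|*\chi*\chi$. Let $\mathsf K=-2g\log|\cdot|-\mathsf L$, with $\mathsf K(0)=-\mathsf L(0)$. The harmonic part of $G$ cancels between $\Omega$ and $\frac12(J,GJ)$, which leaves
$$\log\Omega(c)=\Xi(S_c)+\mathcal E(c),$$
$$\mathcal E=\tfrac14\sum_{i,j}(p_ip_j+q_iq_j)\mathsf K(x_i-x_j)-\tfrac18\iint s(t)s(t')\Delta\mathsf L(t-t').\tag6$$
The form $\mathcal E$ has range $1$.

In a tame configuration, the partial sums of the $p_i$ and of the $q_i$ are bounded. Summation by parts and Lemma 4(b) then give two facts. First,
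$$\Omega(c)=e^{O(K(1+L))}\prod_{i<j}(x_j-x_i)^{-g(p_ip_j+q_iq_j)} .\tag7$$
Second, suppose two tame configurations differ only at one or two points in a unit interval. Suppose these points are at distance at least $d$ from each other and from all other charges, where $d\le1$. Then
$$\Omega(c')/\Omega(c)\le Kd^{-Cg}.\tag8$$

### Stability

Antichiral flips allow unbounded charge to accumulate, and the bulk interaction must control it.

Pair the flips as $(1,2),(3,4),\dots$ and delete every pair that contains an antichiral flip. What remains is the *skeleton* $c^0$. It has at most one antichiral flip, so it is tame. An extra bulk charge is kept in the skeleton.

Let $t_1<\dots<t_N$ be the deleted flips. Put $d_0=d_N=1$ and $d_i=\min(1,t_{i+1}-t_i)$ otherwise. Define
$$D_i=\max(d_{i-1},d_i),\qquad r_i=\min(d_{i-1},d_i),\qquad \mathcal N(c)=\sum_{i=1}^N\Big(1+\log\frac{D_i}{r_i}\Big).$$

**Lemma 5.** *Summing over the configurations with a given skeleton,*
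$$\sum_{c\to c^0}\operatorname{wt}(c)e^{\mathcal N(c)/8}\le e^{K(1+L)}\operatorname{wt}(c^0).\tag9$$
*If all gaps of $c^0$ are at most $\delta\le1/K$, then*
$$\sum_{c\to c^0}\operatorname{wt}(c)\le e^{(L+2)\delta^{1/16}}\operatorname{wt}(c^0).\tag{10}$$

*Proof.* Put $\mathcal L=\sum D_i+\sum(t_{2j}-t_{2j-1})$, so that $\mathcal L\le3L+4$. The deleted pairs meet at most $C\mathcal L$ unit intervals. Define $\Theta$ by
$$\Omega=\Big\langle\prod V_{\gamma e_i}(x_i)\Big\rangle\cdot\prod_{i<j}|x_i-x_j|^{-gm_im_j/2}\cdot e^{\Theta}.$$
We compare each factor for $c$ and for $c^0$.

Let $u_1=-2g\sum e_j\log|z-x_j|$ and $u_2=-\frac g2\sum m_j\log|z-x_j|$, both summed over $c^0$. In the upper half-plane they have harmonic conjugates bounded by $Cg$. Hence $|\nabla u_j|\le Cg/\operatorname{Im}z$, and $e^{\pm2u_j}$ is within a factor $2$ of a positive harmonic function. Put
$$o(t,r)=\sum_{j=1,2}|u_j(t)-u_j(t+ir)| .$$
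By the Poisson formula, $e^{o(\cdot,r)}$ has average at most $C$ on any interval of length comparable to $r$.

*Step 1: the last factor.* $\Theta$ equals $\Xi|_{\zeta=i}-\Xi|_{\zeta=0}$ plus a quadratic form in $s$ with kernel $O((1+|t-t'|)^{-2})$. First replace $U$ by the skeleton's potential $U^0$, keeping $h$. By (4), this changes $\Theta$ by at most $N/2$. The sources are now tame, so changing $h$ costs at most $K\mathcal L$ by Lemma 4(b).

*Step 2: the middle factor.* The deleted pairs are disjoint dipoles with the same orientation, so their mutual factors are at most $1$. Their internal factors have product at most $e^{\mathcal L}\prod D_i^{g/4}$. By the gradient bound on $u_2$, their interaction with $c^0$ is at most $\exp(\sum o(t_i,r_i)+Cg\mathcal N+C\mathcal L)$.

*Step 3: the first factor.* The ratio is the expectation, under $\langle\cdot\rangle_{U^0}$, of the renormalised product $\prod_ie^{e_i(\psi+U^0)(t_i)}$. Here $e_i=\pm\frac12$.

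Let $I_i$ be the interval of length $D_i/2$ adjacent to $t_i$ on the side of its larger gap. Let $B_i$ be the disc of radius $D_i/4$ centred at height $D_i/2$ above the midpoint of $I_i$. These discs are disjoint. Pass to the model with holes $B_i$. By Jensen and Lemma 4(a), the change of normalisation costs at most $e^{K\mathcal L}$.

Now condition on the field outside the holes, and keep only the $M_\sigma$ term in $B_i$, with $\sigma=2e_i$. Let $H$ be the harmonic extension of $\psi+U^0$ into $B_i$, and let $M^0$ be the Dirichlet chaos there.

The function $H\mapsto\log\mathbb E\exp(-\mu\int e^{\sigma H}dM^0)$ is rotation invariant, and concave by Prékopa. So it increases if $H$ is replaced by its value $H_i$ at the centre. By $e^{-x}\le x^{-1/2}$ and scaling, the disc $B_i$ contributes at most
$$C\mu^{-1/2}D_i^{-\omega}e^{-e_iH_i}.$$
The negative moment used here is bounded uniformly for $\gamma\le1$, by Kahane's inequality.

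It remains to bound an exponential moment with charge $\rho=\sum e_i(\delta_{t_i}-\mathrm{unif}_{\partial B_i})$. By Brascamp–Lieb, its logarithm is at most the mean plus the renormalised value of $\frac12(\rho,G\rho)$. By Lemma 4(a) and the gradient bound on $u_1$, the mean is at most $\sum o(t_i,r_i)+Cg\mathcal N+K\mathcal L$.

Spread each $\delta_{t_i}$ over a circle of radius $r_i/8$, obtaining $\tilde\rho$. The renormalised energy is $\frac12(\tilde\rho,G\tilde\rho)+\frac g4\sum\log(r_i/8)$. The $i$-th part of $\tilde\rho$ is the divergence of a vector field supported in $B(t_i,r_i/2)\cup(I_i\times(0,D_i))$, with squared $L^2$ norm at most $C(1+\log(D_i/r_i))$. These supports have bounded overlap. Thomson's principle gives $(\tilde\rho,G\tilde\rho)\le Cg\mathcal N$.

*Step 4: summation.* Each deleted pair has activity at most $\Lambda^2\le Cg\mu$. Steps 2 and 3 use the $u_2$ and $u_1$ parts of $o$ respectively. Hence
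$$\frac{\operatorname{wt}(c)}{\operatorname{wt}(c^0)}\le e^{K\mathcal L+Cg\mathcal N}\prod_{i=1}^N\frac{C\sqrt g\,e^{o(t_i,r_i)}}{D_i}.$$

Moving each $t_i$ by at most $r_i/10$ changes each $d_j$ by a bounded factor. By Fubini over these boxes, we may drop the factors $e^o$ at a cost $C^N$. The choice of types costs $2^N$.

With $\tau_j=\log d_j$ we have $\log(D_i/r_i)=|\tau_i-\tau_{i-1}|$ and
$$\prod_iD_i^{-1}=\prod_{j=1}^{N-1}d_j^{-1}\;e^{-\frac12\sum|\tau_i-\tau_{i-1}|}.$$
Split the sequence into runs at the gaps of length at least $1$. Even with an extra factor $e^{\mathcal N/4}$, a run of $j$ points integrates to at most $(L+2)(C\sqrt g)^j$. Summing over $j$ and over the number of runs gives (9).

In the setting of (10), every $r_i$ is at most $\delta$, and $\mathcal L\le2\sum D_i$. For small $\delta$ this gives $K\mathcal L\le N+\mathcal N/16$. Every run also begins with a step $|\tau_i-\tau_{i-1}|\ge\log(1/2\delta)$. So each run gains a factor $C\delta^{1/16}$, which gives (10). ∎

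For $f=(p',0)$ with $p'=\pm\frac12$, put $f^*=(p',2p')$.

**Lemma 6.**

*(a) $W_{af}$ and $\sum_c\int_0^L\operatorname{wt}(c+\sigma_t)dt$ are locally bounded in $(L,\theta)$. For $L\ge1$ we have $W_{af}\ge e^{-KL}$ and $\sum_ce^{n/8}\operatorname{wt}(c)\le e^{KY}$.*

*(b) If $Y\ge K$ and $\theta\ge40\log L$, then $W_{af^*}\le K\ell^{-Cg}W_{af}$.*

*Proof.* (a) Apply (7) to a skeleton and rescale $[0,L]$ to $[0,1]$. As in Step 2, the paired flips contribute at most $\prod(x_{2j}-x_{2j-1})^g$. The at most three other charges contribute at most the product of their adjacent gaps to the power $-Cg$. By Dirichlet's integral, skeletons with $n$ flips have total weight at most
$$e^{K(1+L)}(L+1/L)^{Cg}\frac{(KY^\omega)^n}{\Gamma(n\omega+\frac12)} .\tag{11}$$
Together with (8) and (9), this gives the upper bounds. Configurations with $n\le1$ give the lower bound.

(b) Put $\delta=\ell^{1/2}$. A skeleton with a gap longer than $\delta$ leaves empty one of at most $2L/\delta$ fixed intervals of length $\delta/2$. Divide that interval into slots of length $10\ell$. In any subset of the slots, insert two chiral flips, at distance at least $\ell$ from each other and from the ends of the slot.

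This changes $\Xi$ by at most $K$ in total. Each inserted pair changes $\mathcal E$ by at least $g\log\ell-C$, and so contributes a factor at least $\Lambda^2/C$ after integration. Hence skeletons with a long gap have total weight at most $KL\delta^{-1}e^{-\ell^{-1/2}/K}W_{af^*}$. Since $L\le\ell^{-1/40}$, the bounds (9) and (10) show that skeletons carry at least a third of $W_{af^*}$.

Now take a skeleton ending in $f^*$, and change its end to $f$. If it has a flip within $\ell$ of $L$, delete the last flip. Otherwise insert a chiral flip in $[L-\ell/2,L-\ell/4]$. Integrating (8) over the position of that flip gives the claim. ∎

## 5. Flatness

Write $a=(p,q)$ and $f=(p',q')$. In the light-cone coordinates $y^\pm=Le^{\pm\theta}$, define
$$w_{af}(y^+,y^-)=e^{\frac g2\theta(p^2-q^2+p'^2-q'^2)}W_{af}(L,\theta).$$

For $u<1$ and $j\in\{0,1\}$, define the chiral gas
$$\mathcal K_j(u;Y)=\sum_{n\equiv j\ (\mathrm{mod}\ 2)}\Lambda^n\int_{0<x_1<\dots<x_n<Y}\prod_{i=1}^{n+1}x_i^{-u\epsilon_i}\prod_{i<l}(x_l-x_i)^{-g\epsilon_i\epsilon_l}\,dx .$$
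Here $\epsilon_i=(-1)^{i-1}$ for $i\le n$, while $x_{n+1}=Y$ and $\epsilon_{n+1}=\frac12(-1)^n$.

**Proposition 7.** *Let $f=(\pm\frac12,0)$. For $0<y^-\le y^+$, in the integrated sense,*
$$\partial_{y^-}w_{af}=\Lambda\,w_{af^*}.\tag{12}$$
*Moreover, with $j$ the parity of the number of flips,*
$$w_{af}(Y,0^+)=\mathcal K_j\big(-2g(p-q)p;Y\big)\,\mathcal G_R(\gamma q).\tag{13}$$

*Proof.* Consider the flow that multiplies $L$ and the chiral positions by $e^\tau$, multiplies the antichiral positions by $e^{-\tau}$, and sends $\theta$ to $\theta-\tau$. It fixes $y^+$ and multiplies $y^-$ by $e^{2\tau}$. Let $\mathcal B$ be its generator on positions, and let $\mathcal J=z\partial_z-\bar z\partial_{\bar z}$.

Off the segment, $(\mathcal J+\mathcal B)\Phi_c=-g\sum m_i=0$. Across the segment, $\Phi_c$ jumps from $U-i\pi gs$ to $U+i\pi gs$. So, as finite measures,
$$\mathcal Je^{\sigma\Phi_c}=-\mathcal Be^{\sigma\Phi_c}+4t\,\sigma s(t)\sin(\pi g/2)\,e^{\sigma U}\delta_{\mathbb R}.$$

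Regard $Z$ as a function of the pair $e^{\pm\Phi}$. Its derivative has kernel $-\mu\varrho^gZ(\Phi+\sigma G_z)$. This kernel is continuous in $z$, and it varies continuously in the supremum norm as $e^{\pm\Phi}$ vary in $L^2$. We may therefore differentiate the rotation invariance of $Z$. Using $\sum p_i=\sum q_i$ for the explicit factors in $\Omega$, we obtain
$$\mathcal B\Omega(c)=\frac g2\sum_i(p_i^2-q_i^2)\,\Omega(c)-4\Lambda^2\sum_\sigma\int_0^Lt\,\sigma s(t)\,\Omega(c+\sigma_t)\,dt .\tag{14}$$

Integrate (14) along the flow in each simplex of positions. The first term cancels against the Jacobian, the change of activities and the prefactor of $w$.

Almost every trajectory meets the boundary of the simplex only where two neighbours of opposite type coincide. The function $\Omega$ extends continuously to these faces.

A chiral and an antichiral flip at $t$ form a bulk charge $\sigma_t$, and their relative speed is $2t$. They separate when the antichiral one is on the left, which means $\sigma=2s(t)$. They collide when $\sigma=-2s(t)$. The net inward flux is therefore
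$$4\Lambda^2\sum_\sigma\int_0^Lt\,\sigma s(t)\,\Omega(c+\sigma_t)\,dt .$$
This cancels the second term of (14) for the configuration with two fewer flips.

The only remaining flux comes from an antichiral flip leaving $L$ at relative speed $2L$. On that face the end is $f^*$. All sums converge absolutely by Lemma 6(a). Hence $dw_{af}/d\tau=2\Lambda y^-w_{af^*}$, which is (12).

For (13), let $L\to0$ with $Y$ fixed. By (10), only skeletons survive. Those with an antichiral flip have an extra factor $e^{-2\omega\theta}$ in (11), so they vanish too. For the others, $\sum e_i=q$ and $R^{gq^2}Z(\Phi_c)/Z(0)\to\mathcal G_R(\gamma q)$. Rescale positions by $e^\theta$, and use dominated convergence, justified by (7). ∎

## 6. The two ends decouple

**Proposition 8.** *For any four ends, $L\ge K$ and $|\theta|\le40\log L$,*
$$\Big|\frac{W_{af}W_{\tilde a\tilde f}}{W_{a\tilde f}W_{\tilde af}}-1\Big|\le e^{-L^{1/5}} .$$

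*Proof.* Sample a pair $(c,\tilde c)$ proportionally to $\operatorname{wt}(c)\operatorname{wt}(\tilde c)$. The left ends are $a,\tilde a$, and the right ends are $f,\tilde f$ in either order. Let $\varsigma=\pm1$ record that order. We must bound $\mathbb E\varsigma$. We do so by resampling how the two replicas are connected across many small windows.

*Good points.* Let $\mathcal X$ be the set of antichiral flips of both replicas, and let $\mathcal X_j=\mathcal X\cap[j,j+1)$. Let $\Delta_j$ be the least diameter of three points of $\mathcal X_j$, or $1$ if there are fewer than three. Put
$$\mathcal N_j=1+|\mathcal X_j|+\log(1/\Delta_j).$$

Two of any three points belong to one replica. If a replica has $l$ deleted flips in $[j,j+1)$, one of their adjacent gaps is at least $1/(l+1)$. Hence $\sum\mathcal N_j\le C(L+\mathcal N(c)+\mathcal N(\tilde c))$. By (9) and Lemma 6(a), outside an event of probability $Ce^{-L}$ we have $\sum\mathcal N_j\le KL$, and there are at most $KL/\ell$ flips.

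Let $K_1$ be a large constant and $\epsilon=\ell/4K_1$. Call $t$ *good* if:

1. $\sum_{|j-t|\le r+1}\mathcal N_j\le K_1r$ for all $r\ge1$;
2. $\operatorname{dist}(t,\mathcal X)\ge1/K_1$;
3. each replica has at most one flip within $2\epsilon$ of $t$, and any such flip lies in the *window* $[t-\epsilon,t+\epsilon]$.

By the Hardy–Littlewood maximal inequality, the bad points have measure at most $L/100$ outside the exceptional event.

Choose independent uniform points in the intervals $[2j\sqrt L,(2j+1)\sqrt L]$ contained in $[1,L-1]$. By Hoeffding's inequality, at least $\sqrt L/8$ of them are good, with probability at least $1-Ce^{-\sqrt L/C}$.

*Resampling.* Condition on the chosen points and on which of them are good. On each stretch outside the good windows, condition also on the unordered pair of restricted configurations. Label the two strands of each stretch by an independent coin.

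At the $j$-th good window, the two strands can be joined in two ways, $\tau_j=\pm1$. Each junction needs no flip if the spins agree, and one chiral flip in the window otherwise. Every such choice preserves the conditioning. Also $\varsigma=\pm\prod\tau_j$.

*Each junction is not too biased.* Let $t$ be good. Condition 1 implies that the restriction of any resulting source to $[t-r,t+r]$ has size at most $Kr^2$. Here restriction means multiplying $s$ and $\xi$ by the indicator. Indeed, any $z$ has at most two points of $\mathcal X_j$ within $\Delta_j/3$ of it.

Start from $r=1$ using Lemma 4(c), and double $r$ repeatedly using Lemma 4(d). The errors are summable, and we obtain two bounds:

- changing the source inside the window changes $\Xi$ by at most $K$;
- the mixed difference of $\Xi$ under exchanging the left parts and exchanging the right parts is at most $K$.

In the form $\mathcal E$ of (6), only interactions across or with the window change. Write $\sum p_i\delta_{x_i}=s'+\xi$. By summation by parts, the terms involving only $s$ contribute at most $Cg\log(1/\epsilon)+C$. The terms involving $\xi$ contribute at most $K$, by conditions 1 and 2. Each flip in the window has integrated activity $2\epsilon\Lambda\ell^{-\omega}\asymp\ell^{-g/2}$.

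So, given all other windows, each value of $\tau_j$ has probability at least $\ell^{Cg}/K\ge L^{-1/4}$.

*The junctions are almost independent.* Consider two windows and fix the two strands between them. The first window changes only what is attached to these strands on the left. The second changes only what is attached on the right. By Lemma 4(d), the mixed difference of the log-weight is at most $KL^{12}e^{-\sqrt L/K}$.

Hence the conditional law has density $1+O(e^{-\sqrt L/K})$ with respect to a product over the windows. It follows that
$$|\mathbb E\varsigma|\le(1-L^{-1/4})^{\sqrt L/8}+Ke^{-\sqrt L/K}.\qquad∎$$

## 7. The shift equation

We first prove an exact identity for the chiral gas. Here $B(\cdot,\cdot)$ is the Beta function.

**Lemma 9.** *For $u<1$,*
$$\mathcal K_1(u;Y)=\Lambda B(1-u,\omega)\,\mathcal K_0(u-2\omega;Y).\tag{15}$$
*Also $K^{-1}\le\mathcal K_1(u;Y)/\mathcal K_0(u;Y)\le K$ for $Y\ge2$.*

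*Proof.* Fix $y_0<y_1<\dots<y_n<Y$. Place charge $u/g$ at $y_0$, charge $-1$ at each of $y_1,\dots,y_n$, and charge $-\frac12$ at $Y$. Place charge $+1$ at a point $x_i$ in each of the $n+1$ gaps. Let $\mathcal I=\prod|z-z'|^{-g\epsilon\epsilon'}$, over pairs of points $z,z'$ with charges $\epsilon,\epsilon'$.

Let $A_n$ be the integral of $\mathcal I$ over $x_0,\dots,x_n$. Let $A_n'$ be the same integral with $x_0$ omitted and $u$ replaced by $2\omega-u$. We claim that
$$A_n=B(1-u,\omega)A_n' .$$
Integrating over $y_1,\dots,y_n$ with $y_0=0$ then gives (15). The case $n=0$ is Euler's integral.

*A differential equation.* Direct differentiation gives the BPZ equation
$$\Big[\frac2g\partial_Y^2+\sum_{z\ne Y}\Big(\frac{\partial_z}{Y-z}+\frac{h(\epsilon_z)}{(Y-z)^2}\Big)\Big]\mathcal I=0,\qquad h(\epsilon)=\epsilon\Big(\omega-\frac{g\epsilon}2\Big).$$
Since $h(1)=1$, the $x_i$ terms are total derivatives. Boundary terms vanish for large $g$ and $-u$. By analytic continuation, the integrals satisfy the equation with the sum restricted to the $y_j$, for all $g>0$ and $u<1$. Since $h(u/g)$ is invariant under $u\mapsto2\omega-u$, both $A_n$ and $A_n'$ solve the same equation.

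*Behaviour as $\delta=Y-y_n\to0$.* We show that both integrals are $\delta^{1+g}$ times a convergent power series in $\delta$. Set $y_n=0$ and $x'=x_n$. After rescaling $x'$, the only problem is the region where $x=x_{n-1}$ lies in a small fixed interval $(-\epsilon,0)$. There the relevant integral is
$$\int_0^\delta dx'\,x'^g(\delta-x')^{g/2}H(x')\int_{-\epsilon}^0|\varkappa(x)|\,dx,\qquad \varkappa(x)=x^g(x-x')^{-g}(x-\delta)^{g/2}H(x).$$
Here $H$ collects the other factors and is analytic near $|x|\le\epsilon$.

Collapse the circle $|x|=\epsilon$ onto the cut of $\varkappa$. On $(-\epsilon,0)$, $(0,x')$ and $(x',\delta)$, the phases of $\varkappa(x+i0)$ are $\frac{\pi g}2$, $-\frac{\pi g}2$ and $\frac{\pi g}2$. The last two contributions cancel under $x\leftrightarrow x'$. So the inner integral may be replaced by a constant times $\int_{|x|=\epsilon}\varkappa$, which is analytic in $(x',\delta)$. This proves the expansion.

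By dominated convergence, the leading coefficients are $B(1+g,\omega)$ times $A_{n-1}$ and $A'_{n-1}$ respectively. The indicial roots of the equation at $\delta=0$ are $1+g$ and $-g/2$. So the leading coefficient determines the series, and the claim follows by induction.

*Comparability.* Inserting a last flip $x\in(x_n,Y)$ multiplies the integrand of $\mathcal K$ by $\Lambda(Y-x)^{g/2}(Y/x)^{\pm u}\Pi$. Here $\Pi$ is an alternating product with
$$\Big(\frac{x-x_n}{Y-x_n}\Big)^g\le\Pi\le1 .$$
Delete the last flip if it exceeds $Y-1$, and otherwise insert one in $[Y-\frac12,Y-\frac14]$. This bounds each parity by $K$ times the other. ∎

**Proposition 10.** *For $-\gamma<\alpha<\gamma/2$,*
$$\frac{\mathcal G(\alpha+\gamma/2)}{\mathcal G(\alpha)}=\frac{\mathcal G_{LZ}(\alpha+\gamma/2)}{\mathcal G_{LZ}(\alpha)} .$$

*Proof.* Let $f=(\pm\frac12,0)$. Integrate (12) along $y^+=Y$, and split the range where $L=Y^{1/41}$, that is, where $e^\theta=Y^{40/41}$.

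For smaller $L$, Lemma 6(b) gives $0\le\partial_{y^-}\log w_{af}\le Ke^{Cg\theta}$. Since $y^-=Ye^{-2\theta}$, this part of the integral tends to zero as $Y\to\infty$.

For larger $L$, (12) and Proposition 8 give
$$\Big|\partial_{y^-}\log\frac{w_{af}}{w_{\tilde af}}\Big|\le e^{-Y^{1/205}}\,\partial_{y^-}\log w_{af}.$$
On this range $\log w_{af}$ increases by at most $KY$, by Lemma 6(a). Hence, uniformly in $R\ge4(Y+2)$,
$$\frac{w_{af}}{w_{\tilde af}}(Y,0^+)\sim\frac{w_{af}}{w_{\tilde af}}(Y,Y)\qquad(Y\to\infty).\tag{16}$$
By symmetry, the same holds at $(0^+,Y)$ for $f=(0,\pm\frac12)$. By Proposition 8, the right side of (16) is asymptotically independent of $f$. We use this twice, together with (13), for $a=(p,q)$ with $p=q+\frac12$ and $-1<q<\frac12$.

First take $\tilde a=-a$, and compare the two ends $f=(\pm\frac12,0)$. This gives
$$\mathcal K_1(-gp;Y)/\mathcal K_0(-gp;Y)\to1 .\tag{17}$$
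Next take $\tilde a=(\frac14,-\frac14)$, and compare $f=(-\frac12,0)$ with $f=(0,\frac12)$. This gives
$$\frac{\mathcal G(\gamma p)}{\mathcal G(\gamma q)}=\lim_{Y\to\infty}\frac{\mathcal K_0(-gp;Y)}{\mathcal K_0(gq;Y)} .\tag{18}$$

It remains to compute the limit. As functions of $u$, the ratios $\mathcal K_j(u;Y)/\mathcal K_0(0;Y)$ are Laplace transforms of positive measures. By Lemma 9 they are bounded in $Y$ at each point of $-2\omega\mathbb N$. Log-convexity and Lemma 9 then bound them locally on all of $u<1$. So they form a normal family on $\operatorname{Re}u<1$.

By (17), the subsequential limits for $j=0$ and $j=1$ coincide. The common limit $\mathcal A$ is log-convex, has $\mathcal A(0)=1$, and satisfies
$$\mathcal A(u)=\Lambda B(1-u,\omega)\,\mathcal A(u-2\omega).$$
By Malmstén's formula for $\log\Gamma$, one solution is
$$\log\mathcal A(u)=\frac u{4\omega}\log\kappa+\int_0^\infty\Big[\frac{e^{-t}(e^{ut}-1)}{(1-e^{-t})(1+e^{-\omega t})}-\frac u2e^{-t}\Big]\frac{dt}t .$$
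Its second derivative tends to $0$ as $u\to-\infty$. The logarithm of any other log-convex solution therefore differs from it by a periodic convex function, which is constant. This is the Bohr–Mollerup argument.

With $v=g(q+\frac14)$, formula (18) now reads
$$\log\frac{\mathcal G(\gamma p)}{\mathcal G(\gamma q)}=-\frac v{2\omega}\log\kappa+\int_0^\infty\Big[ve^{-2t}-\frac{\sinh2vt}{2\sinh t\,\cosh\omega t}\Big]\frac{dt}t .$$
The function $\mathcal G_{LZ}$ satisfies the same equation, since $\sinh^2(gpt)-\sinh^2(gqt)=\sinh(2vt)\sinh(b^2t)$. ∎

## 8. The reflection relation

Let $\mathbb P_{\mathbb T}$ be the law of the free field $\varphi$ on the unit circle. For a free field $\phi$ in the unit disc $\mathbb D$ with boundary values $c+\varphi$, and for $\alpha<Q$, put
$$\Psi_\alpha(c,\varphi)=e^{(\alpha-Q)c}\,\mathbb E\exp\Big(-\mu\int_{\mathbb D}|z|^{-\gamma\alpha}dM_+\Big).$$
We use one theorem from Liouville theory.

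**(C)** [BGKRV, Thm 1.2] $\Psi_\alpha$ extends analytically to all $\alpha\in\mathbb C$. On $|\operatorname{Re}\alpha-Q|<\beta$, the function $e^{\beta\min(c,0)}\Psi_\alpha$ is analytic with values in $L^2(dc\,d\mathbb P_{\mathbb T})$. Moreover $\Psi_{Q-x}=\mathcal R(x)\Psi_{Q+x}$, where
$$\mathcal R(x)=-\Big(\frac{\pi\mu\,\Gamma(b^2)}{\Gamma(1-b^2)}\Big)^{x/b}\frac{\Gamma(1-bx)\,\Gamma(1-x/b)}{\Gamma(1+bx)\,\Gamma(1+x/b)} .$$

**Proposition 11.** *$\mathcal G$ extends analytically to a complex neighbourhood of $(-Q,3Q)$. For small $x$ it satisfies $\mathcal G(Q-x)=\mathcal R(x)\,\mathcal G(Q+x)$.*

*Proof.* Let $\mathbf E$ denote the model in $D$ with the hole $\mathbb D$. Let $(c_t,\varphi_t)$ be the trace of $\phi$ on $|z|=e^{-t}$. Given the trace at $t=0$, $c_t$ is a Brownian motion and $\varphi_t$ is an independent Ornstein–Uhlenbeck process. Define
$$I_t(\alpha)=e^{-(\alpha-Q)^2t/2}\,\mathbf E\Big[e^{Qc_0}\Psi_\alpha(c_t,\varphi_t)\exp\Big(-\mu\sum_\sigma\int_{e^{-t}<|z|<1}|z|^{-\sigma\gamma Q}dM_\sigma\Big)\Big].$$
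Each $I_t$ satisfies the reflection relation. For real $\alpha<Q$, Girsanov's theorem gives
$$I_t(\alpha)=\mathbf E\Big[e^{\alpha c_0}\exp\Big(-\mu\int_{\mathbb D}|z|^{-\gamma\alpha}dM_+-\mu\int_{e^{-t}<|z|<1}|z|^{\gamma\alpha}dM_-\Big)\Big].$$
Hence $\mathcal G_R(\alpha)=I_\infty(\alpha)/I_\infty(0)$ for $|\alpha|<Q$. Also $I_\infty(0)\ge1/K$, by Jensen.

Omitting $M_-$ from the innermost annulus $e^{-t-1}<|z|<e^{-t}$ turns $I_{t+1}$ into $I_t$. This holds for real $\alpha<Q$ by the same computation, and for all $\alpha$ by analyticity. By scaling, the omitted mass is $e^{-2\gamma Qt-\gamma c_t}N_t$. Here $N_t$ is independent of $c_t$ given the initial trace, and $\mathbf EN_t\le K$.

Let $\mathcal D(\varphi_0)$ be the $L^4(\mathbb P_{\mathbb T})$ norm of the transition density from $\varphi_0$ to $\varphi_{t+1}$. By Hölder's inequality and (C),
$$\mathbf E\big[|\Psi_\alpha(c_{t+1},\varphi_{t+1})|^{3/2}\,\big|\,c_0,\varphi_0,c_t\big]\le K\mathcal D(\varphi_0)\,e^{\frac32\beta|c_t|}.$$
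By Mehler's formula and Brascamp–Lieb, $\mathbf E\mathcal D^4\le C$ once $t$ exceeds an absolute constant $t_0$. By Lemma 1, $c_0$ is sub-Gaussian uniformly in $R$.

Now use $1-e^{-y}\le y^\epsilon$ with $\epsilon\le\frac13$, and the conditional Hölder inequality with exponents $\frac32$ and $3$. For $t\ge t_0$ this gives
$$|I_{t+1}(\alpha)-I_t(\alpha)|\le K\exp\Big(t\Big[\tfrac12(\beta+\gamma\epsilon)^2-\tfrac12\operatorname{Re}\big((\alpha-Q)^2\big)-2Q\gamma\epsilon\Big]\Big).$$
The same estimate with $\epsilon=0$ shows that $I_{t_0+1}$ is analytic and locally bounded.

Let $\alpha_0$ be real with $|\alpha_0-Q|<2Q$. Choose $\epsilon$ small, and then $\beta$ slightly larger than $|\alpha_0-Q|$. The bracket is then negative near $\alpha_0$. So $I_t$ converges there, with bounds independent of $R$. Vitali's theorem and Proposition 2 finish the proof. ∎

## 9. Proof of the Theorem

**(a)** We first check that $\mathcal G_{LZ}$ satisfies the same reflection relation, as observed in [FLZZ]. Add $e^{-2bxt}-e^{-2t}$ to its integrand. This represents $\log[\mathcal G_{LZ}(Q-x)/bx]$ as an analytic function near $x=0$. The difference of its values at $x$ and $-x$ is
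$$\frac xb\log\kappa+\int_0^\infty\Big[\sinh(2bxt)\big(\coth t+\coth b^2t-2\big)-2Qxe^{-2t}\Big]\frac{dt}t .$$
By Malmstén's formula this equals $\log(-\mathcal R(x))$.

The ratio $\mathcal H=\mathcal G/\mathcal G_{LZ}$ is even and real-analytic on $(-Q,Q)$, and $\mathcal H(0)=1$. By Proposition 10, it extends to a real-analytic function on $\mathbb R$ with period $\gamma/2$. By Proposition 11, this extension is symmetric about $Q$. So it also has period $2Q$.

If $\gamma^2$ is irrational, the two periods are incommensurable, and $\mathcal H\equiv1$. For the remaining $\gamma$, the continuity in Proposition 2 gives $\mathcal H=1$ near $0$. Analyticity then gives $\mathcal H\equiv1$.

**(b)** Work on the unit cylinder, and let $M=(M_++M_-)([0,T]\times\mathbb T)$. Let $\mathbf H_\mu$ and $\psi_0$ be the Hamiltonian and ground state of [GGV]. By their Theorem 1.2,
$$\big\langle e^{-(\mu'-\mu)M}\big\rangle_\mu=e^{T\lambda_0(\mu)}\big(\psi_0,e^{-T\mathbf H_{\mu'}}\psi_0\big)\le e^{T(\lambda_0(\mu)-\lambda_0(\mu'))}.$$
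Jensen's inequality gives $\lambda_0(\mu')\le\lambda_0(\mu)+4\pi(\mu'-\mu)\langle V_\gamma\rangle_\mu$. So $\lambda_0$ is concave, and $\lambda_0'=4\pi\langle V_\gamma\rangle_\mu$ almost everywhere.

By the scaling relation of [GGV, Thm 1.3] and part (a),
$$\frac d{dR}\lambda_0(\mu R^{\gamma Q})=8\pi\omega\mu R\,\langle V_\gamma\rangle_{\mathcal C_R}\sim8\pi\omega\mu\,\mathcal G_{LZ}(\gamma)\,R .$$
The limit in (b) is therefore $2\omega\mu\,\mathcal G_{LZ}(\gamma)$.

At $\alpha=\gamma$, the fraction in $\mathcal G_{LZ}$ equals $\sinh(2b^2t)(\coth t-\tanh\omega t)$. With $p=b^2/\omega$, Malmstén's formula gives
$$\mathcal G_{LZ}(\gamma)=\kappa^{-p}\,\frac{\Gamma(1+b^2)}{\Gamma(1-b^2)}\,\frac{\Gamma(\frac{1+p}2)\,\Gamma(1-\frac p2)}{\Gamma(\frac{1-p}2)\,\Gamma(1+\frac p2)} .$$
Euler's reflection formula turns $2\omega\mu\,\mathcal G_{LZ}(\gamma)$ into $m^2/(8\sin\pi p)$. ∎
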